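\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{sit}[thm]{Situation}
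\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Varieties of maximal Albanese dimension with negative Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Green and Lazarsfeld proved that $\chi(X,\omega_X) \ge 0$ for every smooth, complex projective variety $X$ of maximal Albanese dimension.
  We show that this inequality is false in every positive characteristic.
  Every abelian variety of dimension at least $3$ has a smooth, generically finite cover with $\chi(X,\omega_X) < 0$, and every abelian variety of dimension at least $9$ contains a smooth fourfold with $\chi(X,\omega_X) < 0$.
  The inequality holds for curves and surfaces, and for smooth threefolds contained in abelian varieties, so both kinds of counterexample occur in the lowest possible dimension.
  The constructions use quotients by infinitesimal group schemes which vary from point to point.
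\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over an algebraically closed field has \emph{maximal Albanese dimension} if it admits a morphism to an abelian variety that is generically finite onto its image.
In characteristic $0$, the generic vanishing theorem states that a general topologically trivial twist of $\omega_X$ then has no higher cohomology.
Much of the birational geometry of irregular varieties rests on the following numerical consequence.
\begin{thm}[\cite{GL}]\label{thm:GL}
  If $X$ is a smooth, complex projective variety of maximal Albanese dimension, then $\chi(X,\omega_X) \ge 0$.
\end{thm}
In characteristic $p$, Hacon--Kov\'acs \cite{HK} and Filipazzi \cite{Fil} showed that the direct image of $\omega_X$ on the abelian variety need not satisfy generic vanishing.
This does not decide the sign of $\chi(X,\omega_X)$:
Filipazzi's examples are surfaces, for which the inequality is true.
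There are also several positive results.
Pink--Roessler \cite{PR} proved generic vanishing under liftability hypotheses, and Hacon--Patakfalvi \cite{HP} established a version up to Frobenius-nilpotent errors.
Combining the latter with a Grauert--Riemenschneider theorem for Witt canonical sheaves, Baudin \cite{Bau} proved that $\chi(X,\omega_X) \ge 0$ for all weakly ordinary varieties of maximal Albanese dimension.
To our knowledge, the general case has remained open, even for smooth subvarieties of abelian varieties.
We settle both questions in the negative.

\subsection*{Our results}
Fix an algebraically closed field $k$ of characteristic $p > 0$.
\begin{mainthm}\label{thm:A}
  Let $A$ be an abelian variety of dimension $n \ge 3$ over $k$.
  \begin{enumerate}[label={\upshape(\roman*)}]
    \item\label{thm:A-general} There are smooth projective varieties $X$ of general type with surjective, generically finite morphisms $X \to A$ for which $\chi(X,\omega_X)$ is arbitrarily negative.
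    \item\label{thm:A-exact} Assume that $A$ is the cube of a supersingular elliptic curve, and let $H$ be a very ample divisor on $A$.
      Then there is such a morphism $X \to A$, purely inseparable of degree $p^2$, with
      \[ \chi(X,\omega_X) = -\frac{p(p-1)(p+2)}{12}\,H^3. \]
  \end{enumerate}
\end{mainthm}
The morphisms that we construct for Theorem~\ref{thm:A} are inseparable and contract divisors.
From dimension $4$ on, neither feature is necessary.
\begin{mainthm}\label{thm:B}
  Let $A$ be an abelian variety of dimension $n \ge 9$ over $k$ and $M$ be a line bundle on $A$.
  Then there are smooth closed subvarieties $X \subset A$ of dimension $4$ with ample canonical bundle for which both $\chi(X,\omega_X)$ and $\chi(X,\omega_X \otimes M)$ are arbitrarily negative.
\end{mainthm}
In Theorem~\ref{thm:A}.\ref{thm:A-general} and Theorem~\ref{thm:B}, the abelian variety may be ordinary or simple.
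\begin{rem}\label{rem:sharp}
  The dimension of $X$ cannot be lowered in either theorem.
  A curve of positive genus has $\chi(\omega) \ge 0$.
  A surface with $\chi(\cO) < 0$ is uniruled, by Noether's formula, the classification of surfaces and \cite{SB}, so it does not have maximal Albanese dimension.
  If $X$ is a smooth threefold in an abelian variety, then $\Omega^1_X$ is globally generated, and hence
  \[ \chi(X,\omega_X) = \tfrac{1}{24}\,c_1(\Omega^1_X)\,c_2(\Omega^1_X) \ge 0 \]
  by \cite[Ex.~12.1.7]{Ful}.
  We do not know whether a threefold with $\chi(X,\omega_X) < 0$ can have a finite, or a separable and generically finite, morphism to an abelian variety.
\end{rem}
\begin{rem}
  For $X$ as in Theorem~\ref{thm:B} and every $P \in \Pic^0(X)$, the sheaves $\omega_X \otimes P$ and $\omega_X \otimes M \otimes P$ have nonzero cohomology in an odd degree.
  Thus generic vanishing and, taking $M$ ample, Kodaira vanishing fail for smooth subvarieties of abelian varieties.
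  The theorem also disproves the characteristic $p$ analog of Koll\'ar's conjecture that $\chi(X,\omega_X) \ge 0$ for varieties with generically large fundamental group \cite[Ch.~18]{Kol}.
\end{rem}

\subsection*{Strategy of the proofs}
Theorem~\ref{thm:A} reduces to the case of threefolds, which takes three steps.
\begin{enumerate}
  \item \emph{Construction of a vector field}.
    On a product of three Tango curves, we consider a derivation $D = \sum s_i^p\,\partial/\partial x_i$ whose coefficients are $p$-th powers of general sections of very ample line bundles.
    It satisfies $D^p = 0$, however large these line bundles are.
  \item \emph{Resolution of the quotient}.
    Near a zero, $D$ is modeled on $\sum \xi_i^p\,\partial/\partial \xi_i$.
    After one blowup, the quotient by $D$ has only toric singularities; see \S~\ref{sect:field}.
    The vector field induced on each exceptional plane is the two-dimensional case of the one used by Hirokado \cite{Hir} for his non-liftable Calabi--Yau threefold.
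  \item \emph{Solution of a difference equation}.
    The kernels of the powers of $D$ filter the structure sheaf.
    This gives a difference equation for Euler characteristics on the quotient, which determines them up to a periodic function.
    In \S~\ref{sect:euler}, we compute that function on the exceptional planes, in the manner of Reid's singular Riemann--Roch formula \cite{Reid}.
\end{enumerate}

For Theorem~\ref{thm:B}, observe that $c_1^4$ has the coefficient $-\frac{1}{720}$ in the fourth Todd polynomial.
We therefore look for fourfolds in abelian varieties whose cotangent bundle has one Chern root much larger than the others.
They come from a variant of the families of abelian varieties of Moret-Bailly \cite{MB}, which R\"ossler--Schr\"oer \cite{RSch} studied over projective spaces of any dimension.
We replace the group scheme $\alpha_p$ in their construction by $\alpha_q$ for a high power $q$ of $p$.
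The cotangent bundle of the resulting family over $\PP^4$ contains the class $\cO(q)$, whereas a twist by $\cO(1)$ suffices to embed the family in projective space.
Suitable complete intersections inherit the large Chern root; see \S~\ref{sect:MB}.

\subsection*{Notation}
Varieties are integral and defined over $k$, and curves are smooth and projective.
The Frobenius twist of $Z$ is $Z^{(p)}$.
We use the same symbol for a divisor or line bundle and its pullbacks.
For $m \in \Z$, we let $\overline{m} \in \{0,\dotsc,p-1\}$ be its residue modulo $p$.
Finally, $\nu = p^2+p+1$ is the number of points of $\PP^2(\F_p)$.

\section{Computing Euler characteristics}

We begin with the elementary formulas that enter the two computations.
\begin{lem}\label{lem:difference}
  For every $v \in \Q[j]$, there is a unique $U \in \Q[j]$ with $\sum_{i=0}^{p-1} U(j+i) = v(j)$.
  Set $\Lambda(v) = U(0)$.
  If $\deg v \le 3$, then
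  \[ p\,\Lambda(v) = v(0) - \frac{p-1}{2}\,v'(0) + \frac{(p-1)(p-2)}{12}\,v''(0) + \frac{(p-1)^2}{24}\,v'''(0). \]
\end{lem}
\begin{proof}
  With $\partial = d/dj$, the equation reads $(1 + e^\partial + \dotsb + e^{(p-1)\partial})U = v$.
  The operator is invertible on polynomials, and
  \[ \frac{p}{1 + e^\partial + \dotsb + e^{(p-1)\partial}} = e^{-(p-1)\partial/2}\,\frac{p\sinh(\partial/2)}{\sinh(p\partial/2)} = e^{-(p-1)\partial/2}\Bigl(1 - \frac{p^2-1}{24}\,\partial^2 + O(\partial^4)\Bigr). \]
  Expanding to third order gives the formula.
\end{proof}
\begin{lem}\label{lem:periodic}
  Let $c(m) = \overline{m}(p-2-\overline{m})/(2p)$ and let $c_0$ be its mean over a period.
  Let $\beta \colon \Z \to \Q$ be the unique $p$-periodic function of mean $0$ with $\beta(m) - \beta(m+1) = c(m) - c_0$.
  Then
  \[ \beta(0) = \frac{p^2-1}{24p}. \]
\end{lem}
\begin{proof}
  Summation by parts gives
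  \[ -p\,\beta(0) = \sum_{m=0}^{p-1} (m+1)\bigl(\beta(m) - \beta(m+1)\bigr) = \sum_{m=0}^{p-1} \Bigl(m - \frac{p-1}{2}\Bigr)c(m). \]
  For $0 \le m \le p-1$, write $2p\,c(m) = m(p-1-m) - m$.
  The first term is invariant under $m \mapsto p-1-m$ and does not contribute.
  The sum is therefore $-\frac{1}{2p} \cdot \frac{p(p^2-1)}{12}$.
\end{proof}
Let $\td$ be the Todd class, so that $\td(x) = x/(1-e^{-x})$ on Chern roots.
Since $e^x\td(-x) = \td(x)$, the Riemann--Roch theorem for a line bundle $M$ on a smooth projective variety $X$ takes the form
\begin{equation}\label{eqn:RR}
  \chi(X,\omega_X \otimes M) = \int_X e^{c_1(M)}\td(\Omega^1_X).
\end{equation}
Suppose that $X$ is a smooth complete intersection of divisors $D_1,\dotsc,D_r$ in a smooth projective variety $T$.
The conormal sequence and the identity $x/\td(-x) = e^x - 1$ show that
\begin{equation}\label{eqn:CI}
  \int_X \alpha\,\td(\Omega^1_X) = \int_T \alpha \prod_{i=1}^r (e^{D_i} - 1)\,\td(\Omega^1_T)
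\end{equation}
for every class $\alpha$ on $T$.

\section{A vector field on a product of curves}\label{sect:field}

\subsection{Tango structures}

The following notion goes back to Tango \cite{Tan} and Raynaud \cite{Ray}.
We allow genus $1$.
\begin{defn}
  A \emph{Tango structure} on a curve $C$ of positive genus is a rational function $x$ with $dx \neq 0$ and $\divi(dx) = pT$ for some divisor $T$.
\end{defn}
\begin{exmp}\label{exmp:supersingular}
  On a supersingular elliptic curve, a nonzero invariant differential is killed by the Cartier operator, so it is of the form $dx$.
  This is a Tango structure with $T = 0$.
\end{exmp}
The next lemma is a standard application of Artin--Schreier theory.
\begin{lem}\label{lem:Tango-cover}
  Every curve $C$ of positive genus has a finite cover with a Tango structure.
\end{lem}
\begin{proof}
  Choose $x \in k(C)$ with $dx \neq 0$ and a nonempty finite set $S \subset C$ containing the support of $\divi(dx)$.
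  For large $m \equiv -1 \pmod p$, Riemann--Roch provides a function $f$ which is regular outside $S$ and has a pole of order exactly $m$ at each point of $S$.
  The cover $y^p - y = f$ is \'etale outside $S$ and totally ramified over $S$, with different exponent $(p-1)(m+1)$.
  On this cover, $dx$ has order $p \operatorname{ord}_s(dx) + (p-1)(m+1)$ above $s \in S$ and order $0$ elsewhere.
  All these numbers are divisible by $p$.
\end{proof}
Until the end of \S~\ref{sect:euler}, we work in the following setting.
\begin{sit}\label{sit:product}
  For $i = 1,2,3$, let $C_i$ be a curve with a Tango structure $x_i$, and write $\divi(dx_i) = pT_i$.
  Set $Z = C_1 \times C_2 \times C_3$ and $K = k(Z)$.
  Let $H$ be a divisor on $Z$ such that the $H - T_i$ are very ample, and choose general rational functions $s_i \in \Hh^0(Z,\cO(H-T_i))$.
  By Bertini's theorem, the corresponding effective divisors meet transversally in a set $\Sigma$ of
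  \[ d = (H-T_1)(H-T_2)(H-T_3) \]
  points.
  Let $\widetilde{Z} \to Z$ be the blowup of $\Sigma$ and $E$ be its exceptional divisor, a disjoint union of $d$ planes.
  Define a derivation of $K$ by
  \[ D = s_1^p\,\frac{\partial}{\partial x_1} + s_2^p\,\frac{\partial}{\partial x_2} + s_3^p\,\frac{\partial}{\partial x_3}. \]
  Let $\pi \colon \widetilde{Z} \to Y$ be the quotient by $D$.
  It is a homeomorphism, and $\cO_Y = \cO_{\widetilde{Z}} \cap K^D$.
\end{sit}
The $\partial/\partial x_i$ commute, have vanishing $p$-th powers, and annihilate the coefficients $s_j^p$.
Hence $D^p = 0$, and $[K : K^D] = p$.
The variety $Y$ is normal and projective, and the relative Frobenius of $\widetilde{Z}$ factors through a finite, purely inseparable morphism $Y \to \widetilde{Z}^{(p)}$ of degree $p^2$.

\subsection{Local structure of $D$}

Fix a point of $Z$.
Let $\eta$ be a local equation of $H$ and $\tau_i \in k(C_i)$ be a local equation of $T_i$.
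The form $\tau_i^{-p}dx_i$ is regular, nowhere vanishing, and killed by the Cartier operator.
It is therefore locally equal to $d\xi_i$ for a regular function $\xi_i$.
The $\xi_i$ are \'etale coordinates on $Z$, and
\begin{equation}\label{eqn:local-D}
  \eta^p D = \sum_{i=1}^3 \sigma_i^p\,\frac{\partial}{\partial \xi_i}, \qquad \sigma_i = s_i\eta/\tau_i.
\end{equation}
The $\sigma_i$ are regular and generate the ideal of $\Sigma$.
\begin{lem}\label{lem:normal-form}
  Every point of $E$ has an open neighborhood in $\widetilde{Z}$ with \'etale coordinates $t,y,z$ and a unit $\varepsilon$ such that $E = \{t = 0\}$ and
  \[ D = (\varepsilon/\eta)^p\,t^{p-1}\,\delta, \qquad \delta = t\frac{\partial}{\partial t} - y\frac{\partial}{\partial y} - z\frac{\partial}{\partial z}. \]
  On each component of $E$, the vector fields $\delta$ vanish at exactly $\nu$ points.
\end{lem}
\begin{proof}
  Let $\fm$ be the maximal ideal of a point of $\Sigma$.
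  After subtracting constants, we may assume that $\xi_i \in \fm$.
  For $a_i \in k$, we have $\eta^pD(\sum a_i\xi_i) = (\sum a_i^{1/p}\sigma_i)^p$.
  The map $\sum a_i\xi_i \mapsto \sum a_i^{1/p}\sigma_i$ is a $p^{-1}$-linear bijection of $\fm/\fm^2$.
  As $k$ is algebraically closed, it has a basis of fixed vectors.
  After linear changes of the $\xi_i$ and of the $\sigma_i$ which preserve (\ref{eqn:local-D}), we may thus assume that $\sigma_i \equiv \xi_i \pmod{\fm^2}$.

  By symmetry, it suffices to treat the chart of the blowup with coordinates $t = \xi_1$, $u = \xi_2/\xi_1$, $v = \xi_3/\xi_1$.
  The function $\varepsilon = \sigma_1/t$ equals $1$ on $E$, and we shrink the chart so that it is a unit.
  Put
  \[ \delta = \frac{t\,\eta^p}{\sigma_1^p}\,D, \qquad y = u - (\sigma_2/\sigma_1)^p, \qquad z = v - (\sigma_3/\sigma_1)^p. \]
  Since $dy = du$ and $dz = dv$, the functions $t,y,z$ are \'etale coordinates.
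  From (\ref{eqn:local-D}) we get $\delta t = t$ and
  \[ \delta y = \delta u = \frac{t}{\sigma_1^p} \cdot \frac{\sigma_2^p - u\sigma_1^p}{t} = -y, \]
  and likewise $\delta z = -z$.
  On $E$, we have $y = u - u^p$ and $z = v - v^p$.
  The zeros of $\delta$ in the three charts are therefore the points $[\xi_1:\xi_2:\xi_3] \in \PP^2(\F_p)$.
\end{proof}
We call these $d\nu$ zeros the \emph{special points}.
On a chart as in Lemma~\ref{lem:normal-form}, we have $\delta^p = \delta$.
Every $\delta$-stable $\cO_Y$-submodule of $K$ is thus the direct sum of its eigensheaves.
We refer to the eigenvalues, which lie in $\F_p$, as \emph{weights}.

\subsection{Resolving the quotient}

\begin{prop}\label{prop:resolution}
  There is a smooth projective threefold $X$ of general type with a birational morphism $X \to Y$ such that $\chi(X,\cO_X) = \chi(Y,\cO_Y)$.
\end{prop}
\begin{proof}
  At a point outside $E$, some $\sigma_i$ is a unit, and $w = \xi_i/\sigma_i^p$ satisfies $\eta^pDw = 1$.
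  Since $(\eta^pD)^p = 0$, Taylor expansion in $w$ gives locally
  \begin{equation}\label{eqn:free}
    \cO_{\widetilde{Z}} = \bigoplus_{j=0}^{p-1} \cO_Y \cdot w^j.
  \end{equation}
  So $\pi$ is flat and $Y$ is smooth there.

  On a chart as in Lemma~\ref{lem:normal-form}, the coordinates define an \'etale morphism to $\mathbf{A}^3$.
  Its relative Frobenius square is cartesian, so the corresponding open subset of $Y$ is \'etale over $\Spec k[t,y,z]^\delta$.
  This is the toric variety of type $\frac{1}{p}(1,-1,-1)$.
  Its only singular point is the origin.
  That point is terminal, because $j + 2(p-j) > p$ for $0 < j < p$.
  A projective toric resolution which is an isomorphism outside the origin is the blowup of an ideal cosupported there, and its structure sheaf has no higher direct images \cite[\S\S~2.6, 3.5]{FulT}.
  Blowing up the corresponding ideal at each special point gives $X \to Y$ with $\chi(\cO_X) = \chi(\cO_Y)$.

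  By (\ref{eqn:local-D}) and Lemma~\ref{lem:normal-form}, the saturated subsheaf of the tangent bundle of $\widetilde{Z}$ spanned by $D$ is isomorphic to $\cO(-pH+(p-1)E)$.
  The canonical bundle formula for quotients by vector fields \cite{RS,Eke} therefore reads
  \[ \pi^*K_Y = K_{\widetilde{Z}} + (p-1)\bigl(pH - (p-1)E\bigr) = K_Z + 2E + (p-1)H + (p-1)^2(H-E). \]
  Here $K_Z$ and $T_1$ are nef, $H$ is ample on $Z$, and $H - T_1 - E$ is effective.
  Thus $K_Y$ is big.
  As $Y$ is terminal, $X$ is of general type.
\end{proof}

\section{The Euler characteristic of the quotient}\label{sect:euler}

For $a,m \in \Z$, consider the following sheaves of rational functions, viewed as coherent sheaves on $Y$:
\[ \cL(a,m) = \cO_{\widetilde{Z}}(paH - mE), \qquad \cK(a,m) = \cL(a,m) \cap K^D. \]
Set $\varphi(a,m) = \chi(Y,\cK(a,m))$.
We want to compute $\varphi(0,0)$.
The sheaf $\cK(1,0)$ is a line bundle with local generator $\eta^{-p}$, and $\cK(a,m) = \cK(1,0)^{\otimes a} \otimes \cK(0,m)$.
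In particular, $\varphi(a,0)$ is a polynomial in $a$.

\subsection{Filtering by the powers of $D$}

\begin{lem}\label{lem:filtration}
  For all $a,m \in \Z$, we have
  \[ \chi\bigl(\widetilde{Z},\cL(a,m)\bigr) = \sum_{j=0}^{p-1} \varphi\bigl(a+j,\,m+(p-1)j\bigr). \]
\end{lem}
\begin{proof}
  Let $N_j = \cL(a,m) \cap \ker D^j$, so that $N_0 = 0$ and $N_p = \cL(a,m)$.
  We show that for $0 \le j \le p-1$, the $\cO_Y$-linear map $D^j$ induces an isomorphism
  \[ N_{j+1}/N_j \xrightarrow{\sim} \cK\bigl(a+j,\,m+(p-1)j\bigr). \]
  This can be checked locally.
  Outside $E$, it follows from (\ref{eqn:free}) and $D^j(w^j) = j!\,\eta^{-pj}$.

  On a chart as in Lemma~\ref{lem:normal-form}, write $D = b\,\delta$ with $b = (\varepsilon/\eta)^pt^{p-1}$.
  The function $b$ has weight $-1$.
  If $f$ has weight $i \in \{0,\dotsc,p-1\}$, it follows that
  \[ D^jf = i(i-1)\dotsm(i-j+1)\,b^jf. \]
  So $N_j$ is the sum of the parts of $\cL(a,m)$ of weights $0,\dotsc,j-1$, and $D^j$ acts on the part of weight $j$ as multiplication by $j!\,b^j$.
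  Multiplication by $b^j$ is an isomorphism from $\cL(a,m)$ to $\cL(a+j,m+(p-1)j)$ which lowers weights by $j$.
  It therefore maps the part of weight $j$ onto $\cK(a+j,m+(p-1)j)$.
\end{proof}

\subsection{The contribution of the exceptional planes}

Let $c$ and $\beta$ be the periodic functions of Lemma~\ref{lem:periodic}.
\begin{lem}\label{lem:planes}
  There is a polynomial $Q \in \Q[m]$ such that for all $a,m \in \Z$,
  \[ \varphi(a,m) - \varphi(a,m+1) = Q(m) + d\nu\,c(m). \]
\end{lem}
\begin{proof}
  Set $\cF_m = \cK(0,m)/\cK(0,m+1)$.
  Since $\cK(1,0)$ is trivial near each component of $E$, the left side is $\chi(\cF_m)$.
  We treat one component at a time.
  Let $S \subset Y$ be its image, with structure sheaf $\cF_0$.

  On a chart as in Lemma~\ref{lem:normal-form}, taking the part of weight $0$ is exact.
  Hence $\cF_m$ is $t^m$ times the part of weight $-m$ of $\cO_E$.
  Because $y$ and $z$ have weight $-1$, the surface $S$ is locally \'etale over the spectrum of $\bigoplus_{i \ge 0} k[y,z]_{pi}$, and $\cF_m$ is pulled back from the module
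  \begin{equation}\label{eqn:module}
    \bigoplus_{i \ge 0} k[y,z]_{\overline{m}+pi}.
  \end{equation}
  Here subscripts denote degrees.
  Away from its $\nu$ special points, $S$ is smooth, $\cF_1$ is invertible, and multiplication identifies $\cF_1^{\otimes m}$ with $\cF_m$.

  At a special point, the local model is the cone over the rational normal curve of degree $p$.
  The blowup of its vertex is the total space of $\cO_{\PP^1}(-p)$.
  The pullback of $\cO_{\PP^1}(\overline{m})$ to this total space is globally generated, has no higher cohomology, and has (\ref{eqn:module}) as its module of sections.
  Let $\rho \colon S' \to S$ be the blowup of the special points, with exceptional curves $\Gamma_1,\dotsc,\Gamma_\nu$, and put $L_m = \rho^*\cF_m/\text{torsion}$.
  It follows that $S'$ is smooth, that $L_m$ is a line bundle with $\chi(S',L_m) = \chi(S,\cF_m)$, and that
  \[ \Gamma_i^2 = -p, \qquad K_{S'} \cdot \Gamma_i = p-2, \qquad L_m \cdot \Gamma_i = \overline{m}. \]

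  The line bundles $L_m$ and $L_1^{\otimes m}$ differ by a divisor supported on the $\Gamma_i$, which is determined by these intersection numbers.
  In terms of the $\Q$-divisor $B = L_1 + \frac{1}{p}\sum \Gamma_i$, which is orthogonal to every $\Gamma_i$, we find
  \[ L_m \equiv mB - \frac{\overline{m}}{p}\sum_{i=1}^\nu \Gamma_i. \]
  Riemann--Roch on $S'$ now gives
  \[ \chi(S,\cF_m) = \chi(\cO_{S'}) + \frac{m^2B^2 - mB \cdot K_{S'}}{2} + \nu\,\frac{\overline{m}(p-2) - \overline{m}^2}{2p}. \]
  Summing over the $d$ components proves the lemma.
\end{proof}
\begin{prop}\label{prop:euler}
  In Situation~\ref{sit:product}, let $r \in \Q[j]$ be the polynomial $r(j) = \chi(Z,\cO(pjH)) - d\,p^3j^3/6$.
  Then
  \[ \chi(Y,\cO_Y) = \frac{p(p-1)(p+2)}{12}\,d + \Lambda(r). \]
\end{prop}
\begin{proof}
  By Lemma~\ref{lem:planes} and the definition of $\beta$, the first difference in $m$ of $\varphi(a,m) - d\nu\,\beta(m)$ is a polynomial in $m$ that does not depend on $a$.
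  Since $\varphi(a,0)$ is a polynomial in $a$, the function $\varphi(a,m) - d\nu\,\beta(m)$ is a polynomial in $(a,m)$.
  Let $U(j)$ be its value at $(j,(p-1)j)$.

  The sum of $\beta((p-1)j)$ over $p$ consecutive values of $j$ is $0$.
  For $j \ge 0$, Lemma~\ref{lem:filtration} therefore yields
  \[ \sum_{i=0}^{p-1} U(j+i) = \chi\bigl(\widetilde{Z},\cO(pjH - (p-1)jE)\bigr) = r(j) + d\,v(j), \qquad v(j) = \frac{p^3j^3}{6} - \binom{(p-1)j+2}{3}. \]
  The second equality holds because the $m$-th power of the maximal ideal of a smooth point on a threefold has colength $\binom{m+2}{3}$.
  We have
  \[ v(0) = 0, \qquad v'(0) = -\frac{p-1}{3}, \qquad v''(0) = -(p-1)^2, \qquad v'''(0) = 3p^2-3p+1. \]
  By Lemma~\ref{lem:difference},
  \[ p\,\Lambda(v) = (p-1)^2\Bigl(\frac{1}{6} - \frac{(p-1)(p-2)}{12} + \frac{3p^2-3p+1}{24}\Bigr) = \frac{(p-1)^2(p^2+3p+1)}{24}. \]
  Now $\chi(\cO_Y) = U(0) + d\nu\,\beta(0) = \Lambda(r) + d\bigl(\Lambda(v) + \nu\,\beta(0)\bigr)$, and Lemma~\ref{lem:periodic} gives
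  \[ \Lambda(v) + \nu\,\beta(0) = \frac{(p-1)^2(p^2+3p+1) + (p^2+p+1)(p^2-1)}{24p} = \frac{p(p-1)(p+2)}{12}. \qedhere \]
\end{proof}

\section{Complete intersections in Moret-Bailly families}\label{sect:MB}

This section is independent of \S\S~\ref{sect:field}--\ref{sect:euler}.

\subsection{The families}

Let $q = p^e$ with $e \ge 1$.
We regard a vector bundle $N$ on a $k$-scheme as a group scheme.
Write $N^{(q)}$ for its pullback by the $e$-th power of the absolute Frobenius, and $\alpha_q(N)$ for the kernel of the relative Frobenius $N \to N^{(q)}$.
The latter is a finite flat group scheme.
Since the relative Frobenius is faithfully flat, the functor $\alpha_q$ takes short exact sequences of vector bundles to short exact sequences.

Every finite commutative group scheme over $k$ embeds in an abelian variety \cite[Thm.~3.1.1]{BBM}.
The following setting therefore exists for every $q$.
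\begin{sit}\label{sit:MB}
  Let $V = k^5$ and $P = \PP^4$ be the space of lines in $V$, with tautological sequence
  \[ 0 \to \cO(-1) \to V \otimes \cO_P \to N \to 0. \]
  Let $A_0$ be an abelian variety of dimension $g \ge 13$ that contains $G = \alpha_q(V)$.
  Then $\cG = \alpha_q(\cO(-1))$ is a finite flat subgroup scheme of $A_0 \times P$ over $P$.
  Set
  \[ W = A_0/G, \qquad T = (A_0 \times P)/\cG, \]
  and let $f \colon T \to W$ be the natural morphism.
  Let $h = c_1(\cO_P(1))$ and $\theta$ be a very ample divisor on $W$.
\end{sit}
The variety $T$ is an abelian scheme over $P$, hence smooth of dimension $g+4$.
The morphism $T \to W \times P$ is a torsor under $(G \times P)/\cG = \alpha_q(N)$.
In particular, it is finite and surjective.
Thus $T$ is projective, and on $T$ we have
\begin{equation}\label{eqn:numbers}
  h^5 = 0, \qquad \theta^{g+1} = 0, \qquad \theta^gh^4 > 0.
\end{equation}
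\begin{lem}\label{lem:MB}
  In Situation~\ref{sit:MB}, the following hold.
  \begin{enumerate}[label={\upshape(\roman*)}]
    \item\label{lem:MB-todd} We have $\td(\Omega^1_T) = \td(qh)\,\td(h)^{-1}\,\td(-h)^5$.
    \item\label{lem:MB-fibers} The fibers of $f$ have dimension $4$, and their tangent spaces have dimension at most $8$.
    \item\label{lem:MB-ample} The class $h + t\theta$ is very ample on $T$ for all $t \gg 0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $T' \to W \times P$ be the $N$-torsor obtained from $T$ by pushout along $\alpha_q(N) \sub N$.
  It is an affine bundle of relative dimension $4$.
  The relative Frobenius of $N$ induces a morphism $T' \to N^{(q)}$, and $T \subset T'$ is the preimage of the zero section.
  The fibers of $T' \to W$ are smooth of dimension $8$, which proves \ref{lem:MB-fibers}.
  Moreover, $T$ has codimension $4$ in $T'$, so its conormal bundle is the dual of $N^{(q)}$.
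  In the Grothendieck group of $T$, we obtain
  \[ [\Omega^1_T] = [\Omega^1_W] + [\Omega^1_P] + [N^\vee] - [N^{(q),\vee}] = [\Omega^1_W] + [\Omega^1_P] - [\cO(1)] + [\cO(q)]. \]
  Since $\Omega^1_W$ is trivial, \ref{lem:MB-todd} follows from the Euler sequence.

  For \ref{lem:MB-ample}, let $U \subset W$ be an affine open subset and $U_0 \subset A_0$ be its preimage.
  The pushout of the $G$-torsor $U_0 \to U$ to the vector group $V$ is trivial.
  Hence there is a $G$-equivariant morphism $(\xi_0,\dotsc,\xi_4) \colon U_0 \to V$.
  Let $z_0,\dotsc,z_4$ be the homogeneous coordinates on $P$.
  The sections $z_i$ and $z_i\xi_j - z_j\xi_i$ of $\cO(1)$ on $U_0 \times P$ are $\cG$-invariant, so they descend to $f^{-1}(U)$.
  Over $U \times \{z_i \neq 0\}$, the functions $\xi_j - (z_j/z_i)\xi_i$ for $j \neq i$ define an $\alpha_q(N)$-equivariant morphism from $T$ to $N$.
  It is a closed immersion because, locally in the flat topology, it is a translate of the inclusion $\alpha_q(N) \subset N$.
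  Thus these sections embed $f^{-1}(U)$ in a projective space over $U$.
  In other words, $\cO(1)$ is very ample relative to $f$.
  As $\theta$ is ample on $W$, this implies \ref{lem:MB-ample}.
\end{proof}

\subsection{Cutting down to dimension four}

We use a form of the usual general projection argument.
\begin{lem}\label{lem:embedding}
  Let $f \colon T \to W$ be a morphism of projective varieties whose fibers have dimension at most $s$ and tangent spaces of dimension at most $s'$.
  Let $T_r \subset T$ be the intersection of $r$ general members of a very ample linear system.
  Then $T_r \to W$ is a closed immersion over the complement of a closed subset of $W$ of dimension at most
  \[ \dim T + \max\{s,s'-1\} - 2r. \]
\end{lem}
\begin{proof}
  The subschemes of length $2$ contained in fibers of $f$ are parametrized by the complement of the diagonal in $T \times_W T$ and by the projectivized kernel of $df$.
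  Both have dimension at most $\dim T + \max\{s,s'-1\}$.
  Each such subscheme imposes two independent conditions on a very ample linear system.
  By a dimension count on the incidence correspondence, those which lie in a general $T_r$ form a family of at most the stated dimension.
  Outside the closure of its image in $W$, the proper morphism $T_r \to W$ has fibers of length at most $1$, and so it is a closed immersion.
\end{proof}
Let $S(h) \in \Q[[h]]$ be the coefficient of $x^{12}$ in $(e^{x+h}-1)^{12}$.
Its constant term is $1$.
Define $\gamma(q)$ to be the coefficient of $h^4$ in
\[ S(h)\,\td(qh)\,\td(h)^{-1}\,\td(-h)^5. \]
Only the second factor depends on $q$, and $\td(x) = 1 + \frac{x}{2} + \frac{x^2}{12} - \frac{x^4}{720} + \dotsb$.
Consequently,
\begin{equation}\label{eqn:gamma}
  \gamma(q) = -\frac{q^4}{720} + O(q^3),
\end{equation}
with an absolute implied constant.
\begin{prop}\label{prop:fourfolds}
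  In Situation~\ref{sit:MB}, there are smooth closed subvarieties $X_t \subset W$ of dimension $4$, indexed by the integers $t \gg 0$, such that for every fixed power series $R \in \Q[[\theta]]$,
  \[ \int_{X_t} R(\theta)\,\td(\Omega^1_{X_t}) = R(0)\,\gamma(q)\,(\theta^gh^4)\,t^{12} + O(t^{11}) \qquad \text{as } t \to \infty. \]
\end{prop}
\begin{proof}
  Let $T_{12} \subset T$ be the intersection of $12$ general members of the very ample system $|h + t\theta|$.
  It is a smooth variety of dimension $g-8$.
  By Lemma~\ref{lem:MB}.\ref{lem:MB-fibers} and Lemma~\ref{lem:embedding}, the morphism $T_{12} \to W$ is a closed immersion outside a closed subset $\Delta \subset W$ of dimension at most
  \[ (g+4) + 7 - 24 = g-13. \]
  The intersection of $g-12$ general members of $|\theta|$ is disjoint from $\Delta$.
  Let $X_t$ be its preimage in $T_{12}$.
  Then $X_t \to W$ is a closed immersion.
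  Bertini's theorems, applied to the locally closed subvariety $T_{12} \smallsetminus f^{-1}(\Delta)$ of $W$, show that $X_t$ is smooth and irreducible of dimension $4$.

  By (\ref{eqn:CI}), the integral in question equals
  \[ \int_T R(\theta)\,(e^\theta - 1)^{g-12}\,(e^{t\theta+h} - 1)^{12}\,\td(\Omega^1_T). \]
  By Lemma~\ref{lem:MB}.\ref{lem:MB-todd}, the integrand is a power series in $\theta$ and $h$.
  By (\ref{eqn:numbers}), only the monomial $\theta^gh^4$ contributes.
  The second factor is divisible by $\theta^{g-12}$, and $t$ occurs only through $t\theta$.
  The integral is thus a polynomial in $t$ of degree at most $12$, in which $t^{12}$ has the coefficient
  \[ \int_T R(0)\,\theta^{g-12}\,\theta^{12}\,S(h)\,\td(\Omega^1_T) = R(0)\,\gamma(q)\,(\theta^gh^4). \qedhere \]
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
  In Situation~\ref{sit:product}, Proposition~\ref{prop:resolution} provides a smooth projective threefold $X$ of general type with a morphism
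  \[ X \to Y \to \widetilde{Z}^{(p)} \to Z^{(p)} \]
  that is surjective, generically finite, and purely inseparable of degree $p^2$.
  By Serre duality and Proposition~\ref{prop:euler},
  \begin{equation}\label{eqn:final}
    \chi(X,\omega_X) = -\chi(Y,\cO_Y) = -\frac{p(p-1)(p+2)}{12}\,d - \Lambda(r).
  \end{equation}

  \ref{thm:A-exact}.
  As $k$ is perfect, $(A,H)$ is the Frobenius twist of a pair $(Z,H)$ of the same kind.
  Use the Tango structures of Example~\ref{exmp:supersingular}.
  Then $d = H^3$, and $r = 0$ by Riemann--Roch on the abelian threefold $Z$.
  The assertion is (\ref{eqn:final}).

  \ref{thm:A-general}.
  Choose curves $B_1,\dotsc,B_n \subset A$ through the origin whose tangent lines span the tangent space of $A$ there.
  The sum map $\prod B_i \to A$ is then surjective and generically finite.
  By Lemma~\ref{lem:Tango-cover}, there are curves $C_1,C_2,C_3$ with Tango structures such that $C_i^{(p)}$ is a finite cover of $B_i$.
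  Fix an ample divisor $H_0$ on $Z = C_1 \times C_2 \times C_3$ and take $H = aH_0$ with $a \to \infty$.
  We have $d = a^3H_0^3 + O(a^2)$.
  Hence all coefficients of $r$ are $O(a^2)$, and (\ref{eqn:final}) becomes
  \[ \chi(X,\omega_X) = -\frac{p(p-1)(p+2)}{12}\,H_0^3\,a^3 + O(a^2). \]
  For $4 \le i \le n$, let $C_i \to B_i$ be a finite cover of genus $g_i \ge 2$.
  The product $X \times C_4 \times \dotsb \times C_n$ is of general type and is a generically finite cover of $A$.
  Its canonical bundle has Euler characteristic $\chi(X,\omega_X)\prod_{i \ge 4}(g_i-1)$, which tends to $-\infty$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
  By (\ref{eqn:gamma}), we can fix a power $q$ of $p$ with $\gamma(q) < 0$.
  Let $X_t \subset W$ be the fourfolds of Proposition~\ref{prop:fourfolds}.
  They already satisfy $\chi(X_t,\omega_{X_t}) \to -\infty$, and it remains to transfer them to the given abelian variety.

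  Let $\lambda$ be a very ample divisor on $A$, and let $X \subset X_t \times A$ be the intersection of $n$ general members of $|\theta + \lambda|$.
  It is a smooth, irreducible fourfold.
  Apply Lemma~\ref{lem:embedding} to the projection $X_t \times A \to A$, with $s = s' = 4$.
  Since $(n+4) + 4 - 2n < 0$, the morphism $X \to A$ is a closed immersion.
  The canonical bundle of $X_t \subset W$ is globally generated, so $K_X = K_{X_t} + n(\theta+\lambda)$ is ample.

  By (\ref{eqn:RR}), (\ref{eqn:CI}), and the triviality of $\Omega^1_A$,
  \[ \chi(X,\omega_X \otimes M) = \int_{X_t} R_M(\theta)\,\td(\Omega^1_{X_t}), \qquad R_M(\theta) = \int_A e^{c_1(M)}\,(e^{\theta+\lambda} - 1)^n. \]
  The power series $R_M$ does not depend on $t$, and $R_M(0) = \lambda^n > 0$.
  Proposition~\ref{prop:fourfolds} shows that
  \[ \chi(X,\omega_X \otimes M) = (\lambda^n)\,\gamma(q)\,(\theta^gh^4)\,t^{12} + O(t^{11}), \]
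  which tends to $-\infty$.
  The same holds with $\cO_A$ in place of $M$.
\end{proof}
\begin{exmp}
  In Theorem~\ref{thm:A}.\ref{thm:A-exact}, let $H$ be three times the product principal polarization, so that $H^3 = 162$.
  We obtain a threefold with $\chi(X,\omega_X) = -108$ in characteristic $2$ and one with $\chi(X,\omega_X) = -405$ in characteristic $3$.
  Since $h^3(X,\omega_X \otimes P) \le 1$, the first of these has $h^1(X,\omega_X \otimes P) \ge 107$ for every $P \in \Pic^0(X)$.
\end{exmp}

\end{document}
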